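\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Nov}{Nov}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}
\sloppy

\title{Hyperbolic lattices in dimension at least $4$ are not LERF}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20E26, 22E40, 20F65, 57M50}
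\keywords{locally extended residually finite, hyperbolic lattices, reflection groups, special cube complexes, algebraic fibering}

\begin{abstract}
We prove that no lattice in $\Isom(\HH^n)$ with $n\geq 4$ is LERF. This answers a question of Sun and confirms a conjecture of Bogachev, Slavich and Sun. It follows that the fundamental group of a finite volume hyperbolic manifold is LERF if and only if the dimension is at most $3$. We also prove that no lattice in $PU(n,1)$ with $n\geq 4$ is LERF. The proof uses neither arithmeticity nor totally geodesic submanifolds. Its main step shows that each of these lattices contains, as a convex cocompact subgroup, the fundamental group of a compact special square complex with Euler characteristic at least $2$.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup of a group $G$ is {\it separable} if it is an intersection of finite index subgroups. The group $G$ is {\it LERF} (locally extended residually finite) if each of its finitely generated subgroups is separable. This is the property that allows one to promote immersions to embeddings in finite covers.

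Free groups (\cite{Hal}), surface groups (\cite{Sc}) and finite volume hyperbolic $3$-manifold groups (\cite{Ag2,Wi}) are LERF. Sun discovered that the situation changes in dimension $4$. He proved in \cite{Su1,Su2} that arithmetic lattices in $\Isom(\HH^n)$ with $n\geq 4$ are not LERF, apart from the trialitarian lattices in dimension $7$, and he treated several families of nonarithmetic lattices as well. The trialitarian case was settled by Bogachev, Slavich and Sun (\cite{BSS}). Sun asked whether all finite volume hyperbolic manifolds of dimension at least $4$ have nonLERF fundamental groups (Question 6.5 of \cite{Su2}), and a positive answer is conjectured in \cite{BSS}.

These proofs start from totally geodesic $3$-dimensional submanifolds and use their virtual fibrations. For a general lattice, no such submanifolds are available. It is not even known whether a general lattice contains a hyperbolic $3$-manifold group of finite covolume, or whether it acts properly on a CAT(0) cube complex.

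\bigskip

In this paper we prove the conjecture, together with its complex hyperbolic analogue in the same range of dimensions.

\begin{theorem}\label{main}
Let $n\geq 4$, and let $\Gamma$ be a lattice in $\Isom(\HH^n)$ or in $PU(n,1)$. Then $\Gamma$ is not LERF.
\end{theorem}

The lattice may be uniform or nonuniform, and arithmetic or nonarithmetic. With the results in dimensions $2$ and $3$, we get a complete answer for real hyperbolic manifolds.

\begin{corollary}
The fundamental group of a finite volume hyperbolic manifold is LERF if and only if the manifold has dimension at most $3$.
\end{corollary}

In place of $3$-manifolds we use $2$-complexes. We call a square complex $Z$ {\it admissible} if it is compact, connected and special in the sense of \cite{HW}, each vertex link has girth at least $6$ and valence at most $4$, and $\chi(Z)\geq 2$. Since LERFness passes to subgroups, Theorem \ref{main} follows from the next two results.

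\begin{theorem}\label{existence}
Every lattice as in Theorem \ref{main} contains a convex cocompact subgroup isomorphic to the fundamental group of an admissible square complex.
\end{theorem}

\begin{proposition}\label{admissible}
The fundamental group of an admissible square complex is not LERF.
\end{proposition}

\bigskip

There are two main points in the proof.

The first point is to build a $2$-complex with many $2$-cells inside an arbitrary lattice $\Gamma<G$. Bowen (\cite{Bo}) used the Haar measure on $\Gamma\backslash G$ to perturb finite index subgroups of free groups into $\Gamma$. We do something similar for a right-angled reflection group $W<\Isom(\HH^4)$ with $240$ generators and Euler characteristic $1$. Its generators fall into two classes $I$ and $J$. The centralizer of a generator in $J$ is virtually free, so it has finite models in $\Gamma\backslash G$. The difficulty is to make these $120$ models fit together. Here we use that the mirrors in $I$ can be moved independently of one another, because any four nearby mirrors still have a common orthogonal mirror. Moving them at random produces an approximate solution of the gluing equations. We do not need an exact solution, since a small proportion of defects does not change the sign of the Euler characteristic. For the same reason, cusps cause no trouble. Gluing pieces by equidistribution goes back to Kahn and Markovic (\cite{KM}), and gluing pieces labelled by the walls that they meet goes back to Agol (\cite{Ag2}).

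The second point is to pass from positive Euler characteristic to a nonseparable subgroup. Kielak's fibering theorem (\cite{Ki}) gives a subgroup $L=E\rtimes\Z$ with $E$ finitely generated and noncyclic. We have no explicit description of $L$. However, a curvature count shows that $L$ must occupy a large part of the hyperplanes that it crosses, and this forces a suitable $L$ to meet one of its conjugates transversely. These two subgroups take over the role of Sun's two fibered $3$-manifolds. The final obstruction is an algebraic form of the one in \cite{Su1,Su2}, which has its origin in \cite{RW,Liu}.

Section \ref{preliminary} collects the results that we quote. Theorem \ref{existence} is proved in Section \ref{construction}. In Section \ref{fibered} we find the two fibered subgroups, and in Section \ref{nonseparable} we use them to prove Proposition \ref{admissible}. Section \ref{questions} lists some questions that remain open.

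\section{Preliminaries}\label{preliminary}

\subsection{Hyperbolic special groups}

An admissible square complex is nonpositively curved, and its fundamental group is nontrivial, torsion-free and hyperbolic. We write $\Lambda A$ for the limit set of a subgroup $A$ of a hyperbolic group.

\begin{theorem}\label{special}
Let $H$ be a hyperbolic group which is the fundamental group of a compact special cube complex.
\begin{enumerate}
\item Every quasiconvex subgroup of $H$ is separable, and is a retract of a finite index subgroup of $H$ (\cite{HW}).
\item If $A,B<H$ are quasiconvex and $h\in H$, then $AhB$ is closed in the profinite topology (\cite{Mi}).
\item $H$ is virtually RFRS (\cite{Ag1}).
\end{enumerate}
\end{theorem}

The RFRS property passes to subgroups. We use it only through subsection \ref{novikov}. We also need the following standard combination theorems (\cite{Gi,MP,MS}).

\begin{theorem}\label{combination}
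Let $H$ be a torsion-free hyperbolic group.
\begin{enumerate}
\item Let $A_1,A_2<H$ be quasiconvex, and let $C=A_1\cap A_2$. There is a finite set $\Phi\subset H\setminus C$ such that, if $C\leq A_i'\leq A_i$ and $A_i'\cap\Phi=\emptyset$ for $i=1,2$, then $\langle A_1',A_2'\rangle\cong A_1'*_CA_2'$.
\item Let $C<H$ be quasiconvex, and let $u\neq 1$ satisfy $\langle u\rangle\cap C=1$. For all large $k$, the subgroup $\langle C,u^k\rangle$ is quasiconvex and is the free product $C*\langle u^k\rangle$.
\end{enumerate}
\end{theorem}

\subsection{$L^2$-homology and Novikov rings}\label{novikov}

Our references here are \cite{Ki,Lu}. For a RFRS group $A$, the group ring $\Q A$ embeds in the Linnell skew field $\D(A)$, and $b_p^{(2)}(A)=\dim_{\D(A)}H_p(A;\D(A))$. If $A_1<A$ has finite index, then the functors $\D(A)\otimes_{\Q A}-$ and $\D(A_1)\otimes_{\Q A_1}-$ agree on $\Q A$-modules.

Let $\psi:A\to\Z$ be an epimorphism with kernel $N$, and let $\psi(t)=1$. Then $\D(A)$ is the Ore field of fractions of the twisted Laurent polynomial ring $\D(N)[t^{\pm1}]$. So $H_p(A;\D(A))$ is a localization of $H_p(N;\D(N))$. In particular, $b_1^{(2)}(A)=0$ if $N$ is finitely generated, and $b_2^{(2)}(A)=0$ if $N$ is free.

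The {\it Novikov ring} $\Nov(A,\psi)$ is the ring of twisted Laurent series $\Q N((t))$. Both it and $\D(A)$ lie in the skew field $\D(N)((t))$. Suppose that $A$ is finitely generated. By Sikorav's theorem (see \cite{Ki}), $N$ is finitely generated if $H_1(A;\Nov(A,\pm\psi))=0$ for both signs. Also, the nonzero integral classes with finitely generated kernel form an open set in the projectivization of $H^1(A;\Q)$ (\cite{BNS}).

\begin{theorem}[Theorem 5.2 of \cite{Ki}]\label{kielak}
Let $A$ be a finitely generated RFRS group. Let $C_*$ be a chain complex of free $\Q A$-modules such that, for $p\leq 1$, the module $C_p$ is finitely generated and $H_p(\D(A)\otimes_{\Q A} C_*)=0$. Then there are a finite index subgroup $A_1<A$ and an open set $U\subset H^1(A_1;\R)$ with the following properties. The set $U$ is invariant under multiplication by nonzero scalars, its closure contains $H^1(A;\R)$, and
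$$H_p(\Nov(A_1,\psi)\otimes_{\Q A_1}C_*)=0\quad\text{for all } \psi\in U \text{ and } p\leq 1.$$
\end{theorem}

\section{Admissible square complexes in lattices}\label{construction}

In this section we prove Theorem \ref{existence}. Let $\F$ be $\R$ or $\mathbb{C}$, let $n\geq4$, and let $G$ be the group $O(n,1)$ or $U(n,1)$ of linear isometries of $\F^{n,1}$. By Selberg's lemma, a finite index subgroup of the given lattice lifts to a torsion-free lattice in $G$. So we assume that $\Gamma<G$ is a torsion-free lattice. We give $X=\Gamma\backslash G$ its Haar probability measure, which is invariant under the right action of $G$.

Let $\mathcal{S}=\{m\in\F^{n,1}\mid\langle m,m\rangle=1\}$. For $m\in\mathcal{S}$, let $R_m\in G$ be the reflection $R_m(\xi)=\xi-2\langle \xi,m\rangle m$.

\subsection{A reflection group with Euler characteristic $1$}

We use a configuration of points in $S^3$ known in the physics literature as polytope $240$ (see \cite{SM}).

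Let $I\subset S^3$ be the binary icosahedral group, which is the vertex set of the $600$-cell, and let $\phi=(1+\sqrt5)/2$. The Euclidean inner product of two distinct vertices is $\phi/2$ if they span an edge, and is at most $1/2$ otherwise. No five vertices pairwise span edges, since they would be linearly independent. Choose a tetrahedral cell with vertices $a_1,\dots,a_4$, and let $q=(a_1+\dots+a_4)/\sqrt{4+6\phi}\in S^3$ be its center. Then
$$q\cdot a_i=c:=\tfrac14\sqrt{4+6\phi}>0.92,\qquad q\cdot a\leq\frac{3\phi+1}{2\sqrt{4+6\phi}}<0.8$$
for every other $a\in I$.

Put $J=Iq$ and $S=I\sqcup J$. Let $\Delta$ be the graph with vertex set $S$ in which $s\sim t$ if $s\cdot t=c$. Left multiplication by $I$ is transitive on $I$ and on $J$, so $\Delta$ is a $4$-regular bipartite graph with $240$ vertices and $480$ edges. If $s,t$ are distinct and not adjacent, then $s\cdot t\leq\phi/2<0.81<2c-1$. Define
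$$\nu_s=\frac{(s,\sqrt c)}{\sqrt{1-c}}\in\R^{4,1}\subset\F^{n,1},\qquad\text{so that}\qquad\langle\nu_s,\nu_t\rangle=\frac{s\cdot t-c}{1-c}.$$
This product equals $1$ if $s=t$, equals $0$ if $s\sim t$, and is less than $-1$ otherwise. So the hyperplanes $\nu_s^\perp$ bound a right-angled polyhedron in $\HH^4$ with no asymptotic walls. Let
$$W=\langle S\mid s^2=1,\ st=ts\text{ if }s\sim t\rangle .$$
The representation $\rho:W\to G$ with $\rho(s)=R_{\nu_s}$ is faithful and convex cocompact (Theorem 4.7 of \cite{DH}).

The graph $\Delta$ has no $4$-cycle, because $\R^{4,1}$ does not contain two orthogonal planes of signature $(1,1)$. So its girth is at least $6$.

We use the letters $e,e'$ for elements of $I$, and $v,w$ for elements of $J$. Let $\lk(v)$ be the set of four neighbors of $v$, and let $\st(v)=\lk(v)\cup\{v\}$. Let $F_v=\langle\lk(v)\rangle$ and $W_v=\langle\st(v)\rangle=F_v\times\langle v\rangle$. The group $F_v$ is a free product of four groups of order $2$. The four points of $\lk(v)$ are linearly independent, so $\nu^v=(\nu_s)_{s\in\st(v)}$ is a basis of $\R^{4,1}$.

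Let $M<G$ be the pointwise stabilizer of $\R^{4,1}$. It is compact and commutes with $\rho(W)$.

\subsection{Completing an approximate gluing}

\begin{definition}
A {\it $W$-graph} is a nonempty finite set $Z$ with a partially defined involution $z\mapsto zs$ for each $s\in S$, subject to the following rule. If $s\sim t$ and both $zs$ and $zt$ are defined, then $zst$ and $zts$ are defined and equal. A point $z$ is {\it full} if $zs$ is defined for all $s\in S$. We write $Z_v$ for the set of points at which $v$ is defined. We define {\it $W_v$-graphs} in the same way, using only the generators in $\st(v)$.
\end{definition}

Involutions are allowed to have fixed points. The next lemma is purely combinatorial. It uses Hall's completion of a graph to a covering (\cite{Hal}).

\begin{lemma}\label{completion}
For each $\eta>0$ there is $\beta>0$ with the following property. For each $v\in J$, let $Y_v$ be a $W_v$-graph on which $v$ is defined everywhere. Let $T$ be a nonempty finite set with partial involutions $e\in I$ and maps $y_v:T\to Y_v$, and suppose that:
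\begin{itemize}
\item $y_v(ze)=y_v(z)e$ whenever $ze$ is defined and $e\sim v$;
\item each fiber of $y_v$ has at most $(1+\beta)|T|/|Y_v|$ points;
\item there are at most $\beta|T|$ points of $T$ at which some $e\in I$ is undefined.
\end{itemize}
Then there are a $W$-graph $Z$ with at most $\eta|Z|$ nonfull points, and maps $y_v:Z_v\to Y_v$, such that the following hold.
\begin{enumerate}
\item Each point lies in some $Z_v$. If $ze$ is defined, then $z\in Z_v$ for some $v\sim e$.
\item If $z\in Z_v$, $s\in\st(v)$ and $zs$ is defined, then $y_v(zs)=y_v(z)s$.
\item If $z\in Z_v\cap Z_w$ with $v\neq w$, then $(y_v(z),y_w(z))=(y_v(z'),y_w(z'))$ for some $z'\in T$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a set $Z$, subsets $Z_v$ and the involutions $e\in I$. The involutions $v\in J$ come last.

Fix a large integer $k$, and regard $T$ as a graph. For $0\leq j<k$, let $T_j$ be the set of points at distance greater than $j$ from every point at which some $e$ is undefined. Since $|I|=120$, we have $|T_j|\geq(1-121^k\beta)|T|$. Start with the disjoint union of the graphs $T_j$, and put all of its points in every $Z_v$. Whenever $z\in T_j$ and $ze\notin T_j$, add a new point and join it to this copy of $z$ by $e$. Put the new point in $Z_v$ exactly for $v\sim e$, with the label $y_v(ze)$. Now every $e$ is defined at every point of $\bigsqcup T_j$.

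A point $z'\in T$ can occur as the missing neighbor $ze$ for only one value of $j$. So it accounts for at most $k+4$ points of $Z_v$, and the fibers of $y_v:Z_v\to Y_v$ have at most
$$d_v=\big\lfloor(k+4)(1+\beta)|T|/|Y_v|\big\rfloor$$
points. Add further points, each lying in only one $Z_v$, so that all these fibers have exactly $d_v$ points. Then
$$\Big|Z\setminus\bigsqcup T_j\Big|\leq120\big((k+4)(1+\beta)-k(1-121^k\beta)\big)|T|.$$
This is at most $\eta|Z|$ if $k$ is large and $\beta$ is small in terms of $k$.

Suppose that $e\sim v$, $y\in Y_v$ and $ye$ is defined. So far $e$ matches a part of the fiber over $y$ with a part of the fiber over $ye$. Extend it to an involution matching the whole fibers. The extensions for different $v$ do not interfere. Indeed, a point at which $e$ was undefined lies in $Z_v$ for at most one $v\sim e$, since $\Delta$ has no $4$-cycle. After this step, for $z\in Z_v$ and $e\sim v$, the point $ze$ is defined if and only if $y_v(z)e$ is. In that case $ze$ lies in $Z_v$ and has the label $y_v(z)e$.

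If we extend the partial involutions by fixed points, then $F_v$ acts on $Z_v$ and $Y_v$. The map $y_v$ is equivariant, and the action on $Y_v$ commutes with $v$. Let $Q_v$ be a finite quotient of $F_v$ through which both actions factor. Since all fibers have the same size, there is an involution $\kappa$ of the set $Z_v$ covering $y\mapsto yv$. The formula
$$(z,f)\,v=(\kappa(zf^{-1})f,\ f)$$
defines an involution of $Z_v\times Q_v$. It covers $y\mapsto yv$ and commutes with the diagonal action of $F_v$.

Finally, replace $Z$ by $Z\times\prod_wQ_w$. Let $e$ act by its partial involution on $Z$, by right multiplication on $Q_w$ for $w\sim e$, and trivially on the other factors. Let $v$ act on $Z_v\times Q_v$ as above, and trivially on the other factors. For $e\sim v$, the domain of $e$ in $Y_v$ is invariant under $v$. So the result is a $W$-graph. The points over $\bigsqcup T_j$ are full, and (1)--(3) hold by construction.
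\end{proof}

\subsection{An approximate solution of the gluing equations}

For $v\in J$, let $\mathcal{C}_v$ be the manifold of tuples $\tau=(\tau_s)_{s\in\st(v)}$ in $\mathcal{S}$ that span a subspace of signature $(4,1)$ and satisfy $\tau_v\perp\tau_e$ for all $e\in\lk(v)$. The group $G$ acts properly on $\mathcal{C}_v$, and the stabilizer of $\nu^v$ is $M$. Let $\mathcal{Y}_v=\Gamma\backslash\mathcal{C}_v$. For $x=\Gamma g\in X$, we write $x\tau$ for the class of $g\tau$ in $\mathcal{Y}_v$.

The group $W_v$ acts on the right on $\mathcal{C}_v$ and on $\mathcal{Y}_v$, by reflecting the whole tuple in one of its members: $\tau\cdot s=R_{\tau_s}\tau$. It also acts on $X\times\mathcal{C}_v$ by $(x,\tau)\cdot s=(xR_{\tau_s},\tau)$, and the map $(x,\tau)\mapsto x\tau$ is equivariant. The action on $X\times\mathcal{C}_v$ preserves the product of the Haar measure with any measure on $\mathcal{C}_v$.

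The following lemma is the heart of the construction.

\begin{lemma}\label{measure}
Let $\delta>0$, and for each $v\in J$ let $U_v\subset\mathcal{C}_v$ be a neighborhood of $\nu^v$. There is a random element $(\tau^v)_{v\in J}$ of $\prod U_v$ with the following property. Let $x\in X$ be Haar distributed and independent of $(\tau^v)$, and let $\mu$ be the law of $(x\tau^v)_{v\in J}$ on $\prod\mathcal{Y}_v$. Then:
\begin{enumerate}
\item The marginal $\mu_v$ on $\mathcal{Y}_v$ is $W_v$-invariant, and $\mu$ is absolutely continuous with respect to $\bigotimes_v\mu_v$.
\item For each $e\in I$, the diagonal action of $e$ moves the marginal of $\mu$ on $\prod_{v\sim e}\mathcal{Y}_v$ by less than $\delta$ in total variation.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $[\xi]=\xi/\sqrt{\langle\xi,\xi\rangle}$ for a positive vector $\xi$. We make the following choices independently. For each $s\in S$, choose $m_s\in\mathcal{S}$ according to a continuous density supported in a small neighborhood of $\nu_s$. For each edge $e\sim v$, choose $\xi_{ev}$ and $\xi'_{ev}$ uniformly in the Euclidean unit ball of $\F^{n+1}$. For a small $\sigma>0$, put
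$$\tau^v_e=\big[m_e+\sigma(\xi_{ev}-R_{m_e}\xi'_{ev})\big].$$
Let $\tau^v_v$ be the normalized orthogonal projection of $m_v$ to the orthogonal complement of the four vectors $\tau^v_e$. If the supports and $\sigma$ are small, then $\tau^v\in U_v$. We now fix the densities and let $\sigma$ tend to $0$.

The invariance of $\mu_v$ was explained before the lemma. Given $x$ and $(m_e)_{e\in I}$, the points $x\tau^v$ are independent, and each has a density on the manifold $\mathcal{Y}_v$. So $\mu$ is absolutely continuous with respect to a product measure, and hence with respect to the product of its marginals. This proves (1).

For (2), fix $e$. For $v\sim e$, put $h_v=R_{m_e}R_{\tau^v_e}$. Then $h_v\to1$ uniformly as $\sigma\to0$, and
$$(x\tau^v)\cdot e=(xR_{m_e})(h_v\tau^v).$$
The point $xR_{m_e}$ does not depend on $v$. It is Haar distributed and independent of all the vectors that we chose. So it suffices to show that the laws of $(h_v\tau^v)_{v\sim e}$ and $(\tau^v)_{v\sim e}$ are close in total variation.

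The family $(\tau^v)_{v\sim e}$ is built from two groups of data. The first group consists of $m_e$ and the pairs $(\xi_{ev},\xi'_{ev})$ with $v\sim e$. The second consists of the $16$ vectors $m_v$ and $\tau^v_{e'}$, where $v\sim e$ and $e'\in\lk(v)\setminus\{e\}$. Since $\Delta$ has no $4$-cycle, the twelve indices $e'$ are distinct. So the $16$ vectors are independent of each other and of the first group. Moreover, their joint density converges in $L^1$ as $\sigma\to0$, because the maps $m\mapsto[m+\sigma(\xi-R_m\xi')]$ tend to the identity in the $C^1$ topology, uniformly in $\xi,\xi'$. Now
$$h_v\tau^v_e=-R_{m_e}\tau^v_e=\big[m_e+\sigma(\xi'_{ev}-R_{m_e}\xi_{ev})\big].$$
So $h_v\tau^v$ is the tuple obtained by exchanging $\xi_{ev}$ with $\xi'_{ev}$, and applying $h_v$ to the four vectors of the second group that belong to $v$. The exchange preserves the law of the first group. Given the first group, the elements $h_v$ are fixed and close to $1$. By continuity of translation in $L^1$, they change the law of the second group by an amount that tends to $0$ uniformly. This proves (2).
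\end{proof}

\subsection{Finite models}

Let $\tau^v\in U_v$ be as in Lemma \ref{measure}. Let $\lambda_v$ be the law of $(x,\tau^v)$ on $\Omega_v=X\times U_v$, and fix a metric on $\Omega_v$. The next lemma is an easy version of Bowen's argument (\cite{Bo}).

\begin{lemma}\label{models}
There is a sequence of finite $W_v$-sets $Y$ with maps $\iota:Y\to\Omega_v$ that commute with $v$ and have the following properties. For a uniformly random $y\in Y$, the law of $\iota(y)$ converges weakly to $\lambda_v$. For each $e\in\lk(v)$, the distance from $\iota(ye)$ to $\iota(y)e$ converges to $0$ in probability.
\end{lemma}

\begin{proof}
Take a sequence $\omega_1,\omega_2,\dots$ that is equidistributed for $\lambda_v$. Let $Y$ consist of the $2k$ points $\omega_i$ and $\omega_iv$ with $i\leq k$, counted with multiplicity. Fix $e\in\lk(v)$. The group $\langle e,v\rangle$ of order $4$ preserves $\lambda_v$, and it acts freely on $\Omega_v$ since $\Gamma$ is torsion-free. So all but an arbitrarily small part of $\lambda_v$ is covered by finitely many disjoint sets that have small diameter and null boundary, and are freely permuted by $\langle e,v\rangle$.

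For each orbit $\{B,Be,Bv,Bev\}$ of these sets, match as many points of $Y$ in $B$ as possible with points in $Be$. Transport this matching by $v$ to a matching between $Bv$ and $Bev$. Let $e$ exchange matched points and fix the others. Then $e$ commutes with $v$, and the proportion of unmatched points is small when $k$ is large. There are no relations between different elements of $\lk(v)$, so this defines an action of $W_v$.
\end{proof}

\begin{proposition}\label{pseudoorbit}
For each $\eta>0$ there is a compact set $K\subset X$ with the following property. For every neighborhood $\N$ of $M$ in $G$, there are a $W$-graph $Z$ with at most $\eta|Z|$ nonfull points and a map $x:Z\to K$, such that
$$x(zs)\in x(z)\rho(s)\N\qquad\text{whenever $zs$ is defined.}$$
\end{proposition}

\begin{proof}
Let $\beta$ be given by Lemma \ref{completion}, and let $\delta$ be much smaller than $\beta$. The constants implicit in $O(\delta)$ below are absolute. Choose a compact set $K$ whose interior has measure greater than $1-\delta$.

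Given $\N$, choose a symmetric open neighborhood $\N_0$ of $M$ with $\N_0^2\rho(s)\N_0^3\subset\rho(s)\N$ for all $s$. This is possible because $M$ is a compact group commuting with $\rho(W)$. Choose open neighborhoods $U_v$ of $\nu^v$ so small that $R_{\tau_s}\in\rho(s)\N_0$ for $\tau\in U_v$, and $hU_v\cap U_v\neq\emptyset$ implies $h\in\N_0$. The latter is possible by properness.

Apply Lemma \ref{measure}. The measure $\mu$ is carried by the open set
$$\mathcal{U}=\{(x\tau^v)_{v\in J}\mid x\in X,\ \tau^v\in U_v\}\subset\textstyle\prod_v\mathcal{Y}_v.$$
Choose a continuous function $f\geq0$ with compact support in $\mathcal{U}$ that is within $\delta$ of the density of $\mu$ in $L^1(\bigotimes\mu_v)$.

Take finite models $Y_v$ from Lemma \ref{models}. Write $\iota(y)=(x(y),\tau(y))$, and map $Y_v$ to $\mathcal{Y}_v$ by $y\mapsto x(y)\tau(y)$. For a large integer $N$, let $T$ consist of $\lfloor Nf(\mathbf{y})\rfloor$ copies of each $\mathbf{y}\in\prod Y_v$, and let $y_v:T\to Y_v$ be the projections. Since $f$ is supported in $\mathcal{U}$, for each $z\in T$ there is $x\in X$ with $x(y_v(z))\in x\N_0$ for all $v$. Hence
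\begin{equation}\label{close}
x(y_w(z))\in x(y_v(z))\N_0^2\qquad\text{for all }z\in T\text{ and }v,w\in J.
\end{equation}

For $J'\subset J$, consider the number of points of $T$ over a point of $\prod_{v\in J'}Y_v$, divided by $N\prod_{v\notin J'}|Y_v|$. As the models improve and $N$ grows, this number becomes uniformly close to the integral of $f$ over the coordinates outside $J'$. That integral is a continuous function with compact support, and it is within $\delta$ in $L^1$ of the density of the corresponding marginal of $\mu$. We apply this with $J'=\{v\}$ and with $J'=\{v\mid v\sim e\}$. Let $n_e(\mathbf{y})$ be the number of points of $T$ over $\mathbf{y}\in\prod_{v\sim e}Y_v$. By Lemmas \ref{measure} and \ref{models}, we can arrange that
\begin{equation}\label{counts}
\sum_{y\in Y_v}\Big||y_v^{-1}(y)|-\frac{|T|}{|Y_v|}\Big|=O(\delta)|T|,\qquad
\sum_{\mathbf{y}}|n_e(\mathbf{y})-n_e(\mathbf{y}e)|=O(\delta)|T|.
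\end{equation}
By the second estimate, the diagonal action of $e$ on $\prod_{v\sim e}Y_v$ lifts to a partial involution of $T$ that is undefined at only $O(\delta)|T|$ points.

Next we prune $Y_v$. Remove $y$ unless both $x(y)$ and $x(yv)$ lie in $K$. Keep $e$ defined on an orbit of $\langle e,v\rangle$ only if no point of the orbit was removed, and $x(ye)\in x(y)\rho(e)\N_0$ for each $y$ in the orbit. For a good enough model, this affects $O(\delta)|Y_v|$ points. What remains is a $W_v$-graph on which $v$ is defined everywhere, and
\begin{equation}\label{wall}
x(ys)\in x(y)\rho(s)\N_0\qquad\text{whenever $ys$ is defined.}
\end{equation}
Delete from $T$ all points lying over affected points. Then delete further points, so that the fibers of $y_v$ are no larger than the original value of $|T|/|Y_v|$. By the first estimate in \eqref{counts}, only $O(\delta)|T|$ points are deleted. After restricting the involutions to the remaining points, the hypotheses of Lemma \ref{completion} hold.

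Let $Z$ be the $W$-graph given by that lemma. For $z\in Z$, choose $v$ with $z\in Z_v$ and set $x(z)=x(y_v(z))\in K$. By \eqref{close}, \eqref{wall} and properties (1)--(3) in the lemma, $x(zs)\in x(z)\N_0^2\rho(s)\N_0^3$ whenever $zs$ is defined.
\end{proof}

\subsection{Proof of Theorem \ref{existence}}

\begin{proof}
Apply Proposition \ref{pseudoorbit} with $\eta=1/240$ and a small neighborhood $\N$, to be specified below. Replace $Z$ by $Z\times(\Z/2)^S$, where $s$ acts on the second factor by changing the $s$-coordinate. Then pass to a connected component in which the proportion of nonfull points is at most $\eta$.

Make $Z$ into a square complex, with edges $\{z,zs\}$ and squares $\{z,zs,zst,zt\}$ for $s\sim t$. The link of $z$ is the full subgraph of $\Delta$ spanned by the generators defined at $z$. So $Z$ maps by a local isometry to the quotient of the Davis complex of $W$ by $[W,W]$. That quotient is special, and therefore so is $Z$. If the link of $z$ has $p_z$ vertices and $q_z$ edges, then
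\begin{equation}\label{gaussbonnet}
\chi(Z)=\sum_z\Big(1-\frac{p_z}{2}+\frac{q_z}{4}\Big).
\end{equation}
A full vertex contributes $1-120+120=1$, and any vertex contributes at least $-119$. So $\chi(Z)$ is at least half the number of vertices. There are more than $240$ vertices, so $Z$ is admissible.

For each oriented edge, choose $g(z,s)\in\rho(s)\N$ with $x(zs)=x(z)g(z,s)$. The product of these elements along a backtrack, or around a square, lies close to $M$ and fixes a point of $K$. The sets $K$ and $M$ are compact and do not depend on $\N$, and $\Gamma$ meets each conjugate of $M$ trivially. So all such products are trivial when $\N$ is small. Therefore $x$ lifts to a map $\tilde x$ from the vertices of the universal cover $\tilde Z$ to $G$, with $\tilde x(zs)=\tilde x(z)g(z,s)$. This map is equivariant for a homomorphism $\pi_1(Z)\to\Gamma$.

Fix $o\in\HH^4\subset\HH^n_\F$. The orbit map $w\mapsto\rho(w)o$ is a $(\lambda,C)$-quasi-isometric embedding of $W$, for some $\lambda$ and $C$. Choose $\ell$ such that $\ell$-local $(\lambda,C+1)$-quasigeodesics in $\HH^n_\F$ are uniform quasigeodesics. Since $M$ fixes $o$ and commutes with $\rho(W)$, we can take $\N$ so small that
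$$d\big(g_1\cdots g_ko,\ \rho(s_1\cdots s_k)o\big)<1\qquad\text{whenever }k\leq\ell\text{ and }g_i\in\rho(s_i)\N.$$
The complex $\tilde Z$ embeds convexly in the Davis complex, so its geodesic edge paths spell geodesic words in $W$. Hence $z\mapsto\tilde x(z)o$ is a quasi-isometric embedding. As $\pi_1(Z)$ is torsion-free, $\pi_1(Z)\to\Gamma$ is injective, and its image is convex cocompact.
\end{proof}

\section{Algebraically fibered subgroups}\label{fibered}

From now on $Z$ is an admissible square complex, and $H=\pi_1(Z)$. The aim of this section is the following result.

\begin{proposition}\label{pair}
There are quasiconvex subgroups $A_1,A_2<H$ and finitely generated subgroups $L_i\leq A_i$, such that
$$b_1^{(2)}(L_1)=b_1^{(2)}(L_2)=0,\qquad L_1\cap L_2\neq1,\qquad\Lambda L_1\not\subset\Lambda A_2,\qquad\Lambda L_2\not\subset\Lambda A_1.$$
\end{proposition}

\subsection{Existence of a fibered subgroup}

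Kielak's theorem was applied to groups with nonzero first $L^2$-Betti number in \cite{KL} and \cite{FLS}. In particular, the group $A$ below is incoherent by \cite{FLS}. We need the following more specific conclusion.

\begin{lemma}\label{fiber}
Let $Z'$ be a finite connected aspherical $2$-complex with $\chi(Z')\geq2$, and suppose that $A=\pi_1(Z')$ is virtually RFRS. Then $A$ contains a subgroup $L=E\rtimes\Z$ with $E$ finitely generated and noncyclic. In particular, $b_1^{(2)}(L)=0$.
\end{lemma}

\begin{proof}
We may assume that $A$ is RFRS. Let $C_*$ be the rational cellular chain complex of the universal cover of $Z'$. Choose a set of $A$-orbits of edges that gives a basis of $\D(A)\otimes(C_1/\partial C_2)$. Call the edges in these orbits {\it basic}, and let $B\subset C_1$ be their span. Apply Theorem \ref{kielak} to the complex $C_2\to C_1/B\to0$. We get a finite index subgroup $A_1$ and an epimorphism $\psi:A_1\to\Z$ such that, writing $\Nov^\pm=\Nov(A_1,\pm\psi)$, both maps
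$$\Nov^\pm\otimes_{\Q A_1}B\longrightarrow\Nov^\pm\otimes_{\Q A_1}(C_1/\partial C_2)$$
are surjective. They are also injective. Indeed, $B$ is free, and each map becomes an isomorphism over a skew field that contains both $\Nov^\pm$ and $\D(A_1)$. So there are retractions
$$r^\pm:\Nov^\pm\otimes C_1\to\Nov^\pm\otimes B,\qquad\ker r^\pm=\partial(\Nov^\pm\otimes C_2).$$

Choose an integer height function $h$ on edges with $h(g\varepsilon)=\psi(g)+h(\varepsilon)$ for $g\in A_1$. Chains over $\Nov^+$ are the chains with finitely many cells below each height. For a nonbasic edge $\varepsilon$, write $\varepsilon-r^+(\varepsilon)=\partial\omega$. Keep only the finitely many cells of $\omega$ that have a boundary edge of height at most $h(\varepsilon)$. The boundary of this finite chain is a $1$-cycle in which $\varepsilon$ has coefficient $1$, and all other nonbasic edges are higher than $\varepsilon$. So the endpoints of $\varepsilon$ are joined by a path of basic edges and strictly higher edges. Using $r^-$, they are also joined by a path of basic edges and strictly lower edges.

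There are finitely many $A_1$-orbits of edges. So there is a constant $k$ such that these paths can be chosen within height $k$ of $\varepsilon$, the map $r^+$ lowers heights by at most $k$, and $r^-$ raises heights by at most $k$.

Let $\mathcal{G}$ be the graph formed by all vertices, all basic edges, and the nonbasic edges with $|h|\leq k$. Using the above paths repeatedly, we see that $\mathcal{G}$ is connected. Write an embedded cycle in $\mathcal{G}$ as $\zeta_0+\zeta_1$, where $\zeta_0$ is its basic part. It is a boundary, so $\zeta_0=-r^+(\zeta_1)$ and $\zeta_0=-r^-(\zeta_1)$. Hence all its edges have $|h|\leq2k$. It follows that collapsing all edges with $|h|\leq2k$ turns $\mathcal{G}$ into a tree.

The group $N=\ker\psi$ acts on this tree with trivial edge stabilizers. The collapsed edges form finitely many $N$-orbits. So the vertex stabilizers are finitely generated, and only finitely many orbits of vertices have nontrivial stabilizers. By Grushko's theorem,
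$$N=E_1*\cdots*E_j*F,$$
where $F$ is free and each $E_i$ is finitely generated, noncyclic and freely indecomposable. If $j=0$, then $b_2^{(2)}(A_1)=0$, which contradicts $\chi(A_1)>0$. So $j\geq1$. By Kurosh's theorem, every automorphism of $N$ permutes the conjugacy classes of the $E_i$. Hence some $t\in A_1$ with $\psi(t)\neq0$ normalizes $E_1$, and we take $L=E_1\rtimes\langle t\rangle$.
\end{proof}

\subsection{Fibered subgroups meet their conjugates}

For a subgroup $L<H$, let $Z_L$ be the corresponding cover of $Z$. The {\it hyperplane graph} of a square complex is the disjoint union of its hyperplanes. It has one vertex for each edge of the complex, and two edges for each square.

\begin{lemma}\label{dense}
Let $L<H$ be finitely generated, noncyclic and RFRS, with $b_1^{(2)}(L)=0$. Then there is a finite square complex $Q$ immersed in $Z_L$ whose hyperplane graph has $V>0$ vertices and at least $\frac{13}{8}V$ edges.
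\end{lemma}

\begin{proof}
Take a finite wedge of edge loops in $Z_L$ that generate $L$. Its first homology with coefficients in $\D(L)$ is finite dimensional. Since $H_1(L;\D(L))=0$, it is spanned by the classes of finitely many relators. Wedge on a van Kampen diagram for each of these relators, and fold edges and squares until the map to $Z_L$ is an immersion. Folding is surjective on fundamental groups, and it identifies each relator with the boundary of its diagram. So the resulting finite connected complex $Q_0$ satisfies $H_p(Q_0;\D(L))=0$ for $p\leq1$. Hence $\chi(Q_0)\geq0$.

Collapse squares through free edges as long as possible. Let $Q_1,\dots,Q_j$ be the components of the union of the remaining closed squares. We have $j\geq1$, because a connected graph with $\chi\geq0$ has cyclic fundamental group. Collapsing each $Q_i$ to a point gives a connected graph, so
$$0\leq\chi(Q_0)\leq1+\sum_i(\chi(Q_i)-1).$$
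Therefore some $Q=Q_i$ has $\chi(Q)\geq0$.

Each link of $Q$ has girth at least $6$, and all its valences are between $2$ and $4$. If it has $p$ vertices and $q$ edges, then $p\geq6$ and $2p-q\geq0$. We claim that $2p-q\geq6$ when $p\leq19$. The Moore bound for irregular graphs (\cite{AHL}) gives $p\geq2(1+d+d^2)$, where $d=2q/p-1$. If $q\geq2p-5$, then $d\geq3-10/p$, and so
$$p+140/p-200/p^2\geq26.$$
The left side is convex on $[6,19]$ and is less than $26$ at both endpoints. This proves the claim.

By formula \eqref{gaussbonnet} for $Q$, the average of $2p-q$ over the vertices of $Q$ is at most $4$. So at least one third of the vertices have $p\geq20$, and the average of $p$ is at least $32/3$. The hyperplane graph has $\frac12\sum p$ vertices and $\frac12\sum q$ edges, and
$$\frac{\sum q}{\sum p}\geq2-\frac{4}{32/3}=\frac{13}{8}.\qedhere$$
\end{proof}

Let $Y$ be the hyperplane graph of $Z$. Its valences are at most $4$. Let $R$ be $20$ times its number of edges. We call an element of $H$ {\it short} if it is nontrivial and its conjugacy class is represented by an edge loop of length at most $R$.

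\begin{lemma}\label{overlap}
Let $L$ be as in Lemma \ref{dense}, and let $L\leq B\leq H$. If $B$ contains no short element, then $L\cap gLg^{-1}\neq1$ for some $g\in H\setminus B$.
\end{lemma}

\begin{proof}
Let $\Theta$ and $\hat Y$ be the hyperplane graphs of $Q$ and $Z_B$. We have an immersion $\Theta\to\hat Y$ and a covering $\hat Y\to Y$. Let $V$ and $E$ be the numbers of vertices and edges of $\Theta$, so $\frac{13}{8}V\leq E\leq2V$. Hyperplanes are two-sided and $\pi_1$-injective, so $\hat Y$ has girth greater than $R$.

The graph $\Theta\times_{\hat Y}\Theta$ is a union of components of the fiber product $\Theta\times_Y\Theta$. Suppose that some other component contains a cycle. Then an essential loop in $Z$ has two closed lifts to $Z_L$, whose base points have different images in $Z_B$. These base points correspond to cosets $Lh_1$ and $Lh_2$ with $Bh_1\neq Bh_2$, and $g=h_1h_2^{-1}$ is as required. So we assume that all the other components are trees, and look for a contradiction.

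Call an edge of $\hat Y$ {\it light} if it has at most $2V/R$ preimages in $\Theta$. Fewer than $R$ edges are not light, so they form a forest. Remove from $\Theta\times_{\hat Y}\Theta$ the edges lying over light edges. The rest of it immerses in a forest. So this removal turns $\Theta\times_Y\Theta$ into a forest.

For a vertex $y$ or an edge $\varepsilon$ of $Y$, let $m(y)$ or $m(\varepsilon)$ be its number of preimages in $\Theta$. If $\varepsilon$ has endpoints $y$ and $y'$, put $\bar m(\varepsilon)=\max(m(y),m(y'))$. Since $m(\varepsilon)\leq\min(m(y),m(y'))$, we have
$$\sum_\varepsilon\bar m(\varepsilon)\leq\sum_\varepsilon\big(m(y)+m(y')-m(\varepsilon)\big)\leq4V-E.$$
In $\Theta\times_Y\Theta$, give each vertex over $y$ the weight $1/m(y)$, and each edge over $\varepsilon$ the weight $1/\bar m(\varepsilon)$. The total weight of the vertices is $V$. By the Cauchy--Schwarz inequality, the total weight of the edges is
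$$\sum_\varepsilon\frac{m(\varepsilon)^2}{\bar m(\varepsilon)}\geq\frac{E^2}{4V-E}\geq\frac{169}{152}V.$$
At most $(2V/R)\,m(\varepsilon)$ edges over $\varepsilon$ were removed, and their total weight is at most $2V/R$. So the removed edges weigh at most $V/10$ in all, and the edges of the forest weigh more than $V$.

On the other hand, the edges of a finite forest can be assigned injectively to endpoints, and no edge weighs more than either of its endpoints. So the edges of the forest weigh at most $V$, a contradiction.
\end{proof}

\subsection{Removing short elements}

\begin{lemma}\label{drill}
There is a local isometry $Z'\to Z$, with $Z'$ compact and connected and $\chi(Z')\geq2$, such that $\pi_1(Z')$ contains no nontrivial power of a short element.
\end{lemma}

\begin{proof}
Co-orient the hyperplanes of $Z$. An element $g\neq1$ has a combinatorial axis in $\tilde Z$ (\cite{Hag}). Let $\Pi$ be a hyperplane crossing it. The translates of $\Pi$ that cross the axis with the opposite sign form finitely many $\langle g\rangle$-orbits, represented by $h_1\Pi,\dots,h_j\Pi$. None of the double cosets $\langle g\rangle h_i\Stab(\Pi)$ contains $1$. By Theorem \ref{special} (2), some finite index normal subgroup of $H$ is disjoint from all of them. In the corresponding cover, a lift of a power of $g$ has nonzero intersection number with the image of $\Pi$. Since the cover is regular, every lift of every nontrivial power of $g$ has nonzero intersection number with some hyperplane. This remains true in further finite covers.

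Apply this to a nonempty finite set of elements $g$ that includes representatives of all short conjugacy classes. We get a finite cover $Z_1\to Z$, with $d$ hyperplanes, such that the homomorphism $\pi_1(Z_1)\to\Z^d$ given by intersection numbers is nontrivial. It is nonzero on every nontrivial power of a short element that lies in $\pi_1(Z_1)$.

Consider the cover of $Z_1$ with vertex set $Z_1^{(0)}\times\Z^d$, in which crossing the $i$-th hyperplane positively adds $1$ to the $i$-th coordinate. All its components are infinite. Let $Z_1(k)$ be the subcomplex spanned by $Z_1^{(0)}\times\{1,\dots,k\}^d$. It is locally convex, because the two hyperplanes through a square of $Z_1$ are distinct. We have
$$\chi(Z_1(k))=k^d\chi(Z_1)+O(k^{d-1}).$$
Each component of $Z_1(k)$ has a vertex with some coordinate equal to $1$ or $k$, so there are $O(k^{d-1})$ components. Since $\chi(Z_1)>0$, for large $k$ some component $Z'$ has $\chi(Z')\geq2$. Its fundamental group maps to $0$ in $\Z^d$.
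\end{proof}

\subsection{Proof of Proposition \ref{pair}}

\begin{proof}
Let $A=\pi_1(Z')$ be given by Lemma \ref{drill}. It is quasiconvex in $H$. Applying Lemma \ref{fiber} to a finite cover of $Z'$, we get a finitely generated, noncyclic, RFRS subgroup $L\leq A$ with $b_1^{(2)}(L)=0$. Put
$$\mathcal{A}=\{hA\in H/A\mid\Lambda L\subset h\Lambda A\}.$$
This set contains $A$. It is finite, because a fixed geodesic joining two points of $\Lambda L$ lies uniformly close to every coset in $\mathcal{A}$.

Let $B$ be the stabilizer of the set $\mathcal{A}$ in $H$. Then $L\leq B$, and a finite index subgroup of $B$ lies in $A$. So $B$ contains no short element. By Lemma \ref{overlap}, there is $g\notin B$ with $L\cap gLg^{-1}\neq1$.

The sets $\mathcal{A}$ and $g\mathcal{A}$ are different and have the same size. Choose $h_1A\in\mathcal{A}\setminus g\mathcal{A}$ and $h_2A\in g\mathcal{A}\setminus\mathcal{A}$, and put
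$$A_i=h_iAh_i^{-1},\qquad L_1=L\cap A_1,\qquad L_2=gLg^{-1}\cap A_2.$$
Then $L_1$ and $L_2$ have finite index in $L$ and $gLg^{-1}$ respectively. So they are finitely generated, their first $L^2$-Betti numbers vanish, and their intersection is nontrivial. The conditions on limit sets say exactly that $h_2A\notin\mathcal{A}$ and $h_1A\notin g\mathcal{A}$.
\end{proof}

\section{Construction of nonseparable subgroups}\label{nonseparable}

Let $A_i$ and $L_i$ be as in Proposition \ref{pair}, and fix a nontrivial element $a\in L_1\cap L_2$. Their properties are preserved if we intersect all these groups with a finite index subgroup of $H$ and replace $a$ by a power. We will do so without changing notation. As in \cite{Su2}, we will glue fibered pieces along two edge groups with incompatible multiplicities.

\subsection{An amalgam with fibered classes}

By Theorem \ref{special}, we may assume that $H$ is RFRS and that $a$ is nonzero in $H_1(H;\Q)$. Take free resolutions of $\Q$ over $\Q L_1$ and $\Q L_2$ that are finitely generated in degrees at most $1$. Induce them to $H$, and apply Theorem \ref{kielak} to their direct sum. The closure of the open set $U$ contains a class that is nonzero on $a$. So, after passing to the finite index subgroup, we find $\varphi:H\to\Z$ with $\varphi(a)\neq0$ and $H_1(L_i;\Nov(H,\pm\varphi))=0$.

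As a right $\Q L_i$-module, $\Nov(L_i,\pm\varphi)$ is a direct summand of $\Nov(H,\pm\varphi)$. By Sikorav's theorem, $\ker(\varphi|_{L_i})$ is finitely generated for $i=1,2$. This too is preserved by passing to finite index subgroups.

The subgroup $C=A_1\cap A_2$ is quasiconvex, hence separable, and it contains $a$. By Theorem \ref{combination} (1), after passing to a finite index subgroup containing $C$, we have
$$\langle A_1,A_2\rangle=A_1*_CA_2.$$

Since $\Lambda L_i\not\subset\Lambda C$, some element of $L_i$ has its attracting fixed point outside $\Lambda C$. Let $u_i\in L_i$ be a high power of this element. By Theorem \ref{combination} (2) and Theorem \ref{special} (1), a finite index subgroup of $A_i$ retracts onto $C*\langle u_i\rangle$. Let $B_i\leq A_i$ be the preimage under this retraction of the index $2$ subgroup
$$C*u_iCu_i^{-1}*\langle u_i^2\rangle.$$
Then $u_i\notin B_i$, and there is a homomorphism $\theta_i:B_i\to\Z$ with $\theta_i(\gamma)=0$ and $\theta_i(u_i\gamma u_i^{-1})=\varphi(\gamma)$ for $\gamma\in C$. For a large integer $\ell>|\varphi(a)|$, put $\alpha_i=\ell\varphi+\theta_i:B_i\to\Z$. Then
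\begin{equation}\label{multiplicities}
\alpha_i(\gamma)=\ell\varphi(\gamma),\qquad\alpha_i(u_i\gamma u_i^{-1})=(\ell+1)\varphi(\gamma)\qquad\text{for }\gamma\in C.
\end{equation}
Finite generation of the kernel is an open condition on $L_i\cap B_i$. So for large $\ell$, the three groups
$$N_1=L_1\cap\ker\alpha_1,\qquad N_2=L_2\cap B_2\cap\ker\varphi,\qquad N_2'=L_2\cap\ker\alpha_2$$
are finitely generated. Let $b_i=u_iau_i^{-1}$. Both $a$ and $b_i$ lie in $L_i\cap B_i$. Define
$$P=\langle N_1,\ N_2,\ u_1u_2^{-1},\ b_1N_2'b_1^{-1}\rangle,\qquad w=a^{\ell+1}b_2^{-\ell}.$$
The group $P$ is finitely generated. By \eqref{multiplicities}, $w\in N_2'$, while $\varphi(w)=\varphi(a)\neq0$.

\subsection{Nonseparability of $P$}

\begin{lemma}\label{notin}
The element $w$ does not lie in $P$.
\end{lemma}

\begin{proof}
We construct a right action of $A_1*_CA_2$ with a point that is fixed by $P$ and moved by $w$. Consider the coset spaces
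$$\Omega_1=\ker\alpha_1\backslash A_1,\qquad\Omega_2=\ker(\varphi|_{B_2})\backslash A_2,\qquad\Omega_2'=\ker\alpha_2\backslash A_2,$$
with base points $x_1,x_2,x_2'$. By \eqref{multiplicities}, each of the six points
$$x_1,\ x_1u_1,\ x_1b_1\in\Omega_1,\qquad x_2,\ x_2u_2,\ x_2'\in\Omega_2\sqcup\Omega_2'$$
has the same stabilizer $\ker(\varphi|_C)$ in $C$. Their $C$-orbits are distinct. Indeed, $u_i\notin B_i$, and $\alpha_1(C)\subset\ell\Z$ does not contain $\alpha_1(b_1)=(\ell+1)\varphi(a)$.

Glue $\Omega_1$ to $\Omega_2\sqcup\Omega_2'$ along these $C$-orbits, so that $x_1=x_2$, $x_1u_1=x_2u_2$ and $x_1b_1=x_2'$. To each $C$-orbit $O$ on which one of the groups $A_i$ does not yet act, attach the induced $A_i$-set $O\times_CA_i$ along $O$, and repeat this indefinitely. On the union, $A_1$ and $A_2$ both act, and the two actions agree on $C$. All the given generators of $P$ fix $x_1=x_2$. But $w$ moves $x_2$, since $\varphi(w)\neq0$.
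\end{proof}

\begin{lemma}\label{inclosure}
Every finite index subgroup of $H$ that contains $P$ also contains $w$.
\end{lemma}

\begin{proof}
Let $H$ act on the right on a finite set, and let $x$ be a point fixed by $P$. We show that $w$ fixes $x$. For $g\in H$, let $\pi(g)$ be the size of the orbit $x\langle g\rangle$.

The group $N_1$ fixes $x$ and is normalized by $a$ and $b_1$. So $\langle a,b_1\rangle$ acts on the orbit $x\langle a,b_1\rangle$ through $\alpha_1$. By \eqref{multiplicities}, this orbit can be identified with some $\Z/m$, on which $a$ and $b_1$ act by adding $\ell$ and $\ell+1$. Hence
$$\pi(a)=\frac{m}{\gcd(m,\ell)},\qquad\pi(b_1)=\frac{m}{\gcd(m,\ell+1)}.$$
In the same way, since $N_2$ fixes $x$, the group $\langle a,b_2\rangle$ acts on $x\langle a,b_2\rangle$ through $\varphi$. As $\varphi(b_2)=\varphi(a)$, we get $\pi(b_2)=\pi(a)$. Finally, $\pi(b_i)$ is the size of the orbit of $xu_i$ under $a$, and $xu_1=xu_2$. So $\pi(b_1)=\pi(b_2)$.

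It follows that $\gcd(m,\ell)=\gcd(m,\ell+1)$, so both equal $1$. Thus $a$ is transitive on $\Z/m$, and $xb_1=xa^j$ for some $j$. The group $N_2'$ fixes $xb_1$ and is normalized by $a$, so it fixes $x$. In particular, $w$ fixes $x$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
By Lemmas \ref{notin} and \ref{inclosure}, the finitely generated subgroup $P$ is not separable. So a finite index subgroup of $\pi_1(Z)$ is not LERF, which proves Proposition \ref{admissible}. By Theorem \ref{existence}, the lattice $\Gamma$ contains the fundamental group of an admissible square complex. Subgroups of LERF groups are LERF, so $\Gamma$ is not LERF.
\end{proof}

\section{Further questions}\label{questions}

Our reflection group needs a copy of $\HH^4$, so the proof says nothing about complex dimensions $2$ and $3$.

\begin{question}
Is any lattice in $PU(2,1)$ or $PU(3,1)$ LERF?
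\end{question}

The subgroup $P$ lies in a convex cocompact subgroup of $\Gamma$, so it contains no parabolic element. We have no control over its relations. The following extends Question 6.2 of \cite{Su2}.

\begin{question}
Does every lattice in $\Isom(\HH^n)$ with $n\geq4$ contain a finitely presented nonseparable subgroup?
\end{question}

The complex in Theorem \ref{existence} has a small proportion of defective vertices. Such defects do not matter for the Euler characteristic, but they would not be acceptable in the construction of a closed manifold. So we have avoided the difficulty pointed out in \cite{Su2} without resolving it.

\begin{question}
Does every lattice in $\Isom(\HH^n)$ with $n\geq4$ contain the fundamental group of a finite volume hyperbolic $3$-manifold?
\end{question}

\end{document}
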